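\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}
\DeclareMathOperator{\rea}{Re}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\osc}{osc}

\title[Infinite time blow-up for the Zakharov system]{Infinite time blow-up for the radial Zakharov system: existence in two dimensions and non-existence in three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a radial solution of the Zakharov system can exist for all time and be unbounded in the energy space. In three dimensions we show that it cannot, whatever its mass and energy. In two dimensions we show that it can: for every positive energy, we construct a global solution with the mass of the ground state whose norm grows exponentially. No global radial solution grows faster than exponentially. As a consequence, finite time blow-up is stable under radial perturbations in both dimensions. The proofs rely on localized virial estimates, a radial Gagliardo-Nirenberg inequality with a growing weight, and a logarithmic estimate for the growth of the wave energy.
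\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper is concerned with the Cauchy problem for the Zakharov system
\begin{equation}\label{Z}
i\partial_t u+\Delta u=nu,\qquad \partial_t n+\nabla\cdot v=0,\qquad \partial_t v+\nabla n=-\nabla|u|^2,\qquad (t,x)\in\R\times\R^N,
\end{equation}
where $N=2$ or $N=3$. The system was introduced in \cite{Zakharov} to describe the collapse of Langmuir waves in a plasma. The complex function $u$ is the envelope of the electric field, the real function $n$ is the fluctuation of the ion density, and the real vector field $v$ is the ion velocity.

We write $U=(u,n,v)$ and work in the energy space
\[
X:=H^1(\R^N)\times L^2(\R^N)\times\{v\in L^2(\R^N,\R^N): v\text{ is a gradient}\}.
\]
Its subspace $X_\rad$ consists of the triples for which $u$ and $n$ are radial and $v$ is a radial function times $x$. By Bourgain and Colliander \cite{BC} and Ginibre, Tsutsumi and Velo \cite{GTV}, every $U_0\in X$ generates a maximal solution $U\in C((T_*,T^*),X)$. It depends continuously on $U_0$, and it retains radial symmetry and higher regularity. If $T^*<\infty$, then $\|U(t)\|_X\to\infty$ as $t\nearrow T^*$. The following quantities are conserved:
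\begin{align*}
M&=\|u(t)\|^2_{L^2},\tag{Mass}\\
H&=\int |\nabla u(t)|^2+n(t)|u(t)|^2+\frac12n(t)^2+\frac12|v(t)|^2\,dx.\tag{Energy}
\end{align*}
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q-Q^3=0$ on $\R^N$. Then $(e^{it}Q,-Q^2,0)$ solves \eqref{Z}. We say that $U$ \emph{blows up in infinite time} if
\[
T^*=\infty\quad\text{and}\quad \sup_{t\ge0}\|U(t)\|_X=\infty.
\]

Merle \cite{Merle96} proved that radial solutions with $H<0$ blow up in finite or infinite time. The same alternative appears in the description of the three-dimensional radial flow below the ground state by Guo, Nakanishi and Wang \cite{GNW}, and slightly above it by Guo and Nakanishi \cite{GN26}. Particular finite time blow-up solutions were constructed by Glangetas and Merle \cite{GM1} for $N=2$ (see \cite{GLM} for their stability) and by Yin \cite{Yin} for $N=3$. Very recently, Liu \cite{Liu} removed the infinite time alternative from Merle's theorem, for radial data in $H^2\times H^1\times H^1$ with $H<0$. When $N=2$, solutions with $M<\|Q\|_{L^2}^2$ are bounded. Glangetas and Merle \cite{GM2} showed that those with $M=\|Q\|_{L^2}^2$ are still global. To our knowledge, no solution blowing up in infinite time has been found, and such solutions have not been excluded for general radial data in either dimension.

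Our purpose is to decide this question for radial solutions. The answer depends on the dimension. For $N=3$ it is negative, with no restriction on the mass or the energy.

\begin{theorem}[No infinite time blow-up in three dimensions]\label{theo-3d}
Let $N=3$, $\Gamma\ge1$ and $\tau>0$. There exists $C(\Gamma,\tau)>0$ such that every solution to \eqref{Z} with $U_0\in X_\rad$ and $M+|H|\le\Gamma$ satisfies
\[
\|U(t)\|_X\le C(\Gamma,\tau)\quad\text{whenever}\quad [t-\tau,t+\tau]\subset(T_*,T^*).
\]
In particular, if $T^*=\infty$, then $\sup_{t\ge0}\|U(t)\|_X<\infty$.
\end{theorem}

Thus every radial solution that is known to be unbounded blows up in finite time. For instance, we can complete the dichotomy of \cite{GNW}.

\begin{corollary}\label{coro-GNW}
Let $N=3$ and let $U_0\in X_\rad$ satisfy
\begin{equation}\label{below}
H(U_0)\|u_0\|_{L^2}^2<H(Q,-Q^2,0)\|Q\|_{L^2}^2,\qquad \|\nabla u_0\|_{L^2}^2<\frac34\|u_0\|_{L^4}^4.
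\end{equation}
Then the corresponding solution to \eqref{Z} blows up in finite time in both time directions.
\end{corollary}

\begin{remark}
If the first inequality in \eqref{below} holds and the second fails, the solution scatters \cite{GNW}.
\end{remark}

For $N=2$ the answer is positive, already at the smallest mass for which a solution can be unbounded.

\begin{theorem}[Infinite time blow-up in two dimensions]\label{theo-2d}
Let $N=2$, $\omega>0$ and $\kappa:=\|xQ^2\|_{L^2}$. There exists a solution $U\in C(\R,X_\rad)$ to \eqref{Z} with
\begin{equation}\label{MH}
M=\|Q\|_{L^2}^2,\qquad H=\frac12\omega^2\kappa^2,
\end{equation}
such that for all large $t$, with $\lambda=e^{-\omega t}$ and some $\gamma(t)\in\R$,
\begin{equation}\label{asym}
\|\lambda e^{-i\gamma(t)}u(t,\lambda y)-Q\|_{H^1_y}+\|\lambda^2n(t,\lambda y)+Q^2\|_{L^2_y}+\|\lambda v(t,\lambda y)-\omega yQ^2\|_{L^2_y}\le C\lambda .
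\end{equation}
In particular, $e^{-\omega t}\|\nabla u(t)\|_{L^2}\to\|\nabla Q\|_{L^2}$ as $t\to\infty$. This rate is the largest possible, in the sense that every radial solution satisfying \eqref{MH} obeys
\begin{equation}\label{max-rate}
\limsup_{t\to\infty}\frac1t\log\|\nabla u(t)\|_{L^2}\le\omega.
\end{equation}
\end{theorem}

\begin{remark}
For the cubic Schr\"odinger equation on $\R^2$, which is the subsonic limit of \eqref{Z}, minimal mass blow-up takes place in finite time \cite{Merle93}. Theorem \ref{theo-2d} shows that the Zakharov system also has minimal mass blow-up solutions, but that their collapse takes infinitely long.
\end{remark}

Exponential growth cannot be exceeded at any mass.

\begin{theorem}[Exponential upper bound]\label{theo-exp}
Let $N=2$ and let $U_0\in X_\rad$ be such that $T^*=\infty$. Then $\|U(t)\|_X\le C(U_0)e^{ct}$ for all $t\ge0$, where $c$ depends only on $M$ and $H$.
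\end{theorem}

Our estimates are uniform with respect to the data. They therefore imply that all radial finite time blow-up is stable.

\begin{corollary}\label{coro-life}
Let $N=2$ or $N=3$. The map $T^*:X_\rad\to(0,\infty]$ is continuous. In particular, the set of data leading to finite time blow-up is open in $X_\rad$.
\end{corollary}

\begin{remark}
We do not know whether Theorems \ref{theo-3d} and \ref{theo-exp} hold without symmetry. We also do not construct unbounded global solutions with $M>\|Q\|_{L^2}^2$.
\end{remark}

Our starting point is the idea of Dinh, Majdoub and Saanouni \cite[Lemmas 2.4 and 5.1]{DMS} of using radial Sobolev inequalities to absorb a spatially growing weight in front of the nonlinearity, within the localized virial method of Ogawa and Tsutsumi \cite{OT}. The system \eqref{Z} contains no such weight, and we create one. We localize Merle's virial identity with a cutoff that differs from $1$ by about $|x|^2/R^2$ near the origin. The error is then of the type $\int|x|^2|u|^4dx$, which radial symmetry controls. In exchange, we gain a term that dominates the virial functional itself. Nguyen and Dinh \cite{ND1,ND2} used the localization defect in this way for mass-critical Schr\"odinger equations, and a time-dependent radius was used by Merle, Rapha\"el and Szeftel \cite{MRS}. Liu's proof \cite{Liu} also rests on a localized virial identity.

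This argument bounds the time averages of $\|v\|_{L^2}^2$ and, when $N=3$, those of $\|\nabla u\|^2_{L^2}$. The new step is to show that these averages control the variation of the logarithm of the energy norm (Proposition \ref{prop-growth}). For $N=3$, they also provide a time in every unit interval at which the norm is bounded, and Theorem \ref{theo-3d} follows. The strategy of passing from averaged to uniform bounds goes back to Cazenave's work \cite{Cazenave} on the Klein-Gordon equation. For $N=2$ there need be no such time. We prove Theorem \ref{theo-2d} by the compactness method of Merle \cite{Merle90}, with a combination of energy and virial in the spirit of Rapha\"el and Szeftel \cite{RS}.

The rest of the paper is arranged as follows. Section \ref{S2} contains the virial estimates. In Section \ref{S3}, we estimate the growth of the energy norm. Theorems \ref{theo-3d} and \ref{theo-exp} and the two corollaries are proved in Section \ref{S4}, and Theorem \ref{theo-2d} in Section \ref{S5}.

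\section{Localized virial estimates}\label{S2}

The aim of this section is the following bound, in which the energy may have either sign.

\begin{proposition}\label{prop-aver}
Let $N\in\{2,3\}$, $\Gamma\ge1$ and $\tau>0$. Let $U\in C([\alpha,\beta],X_\rad)$ be a solution to \eqref{Z} with $M+|H|\le\Gamma$ and $\beta-\alpha\ge2\tau$. Then
\begin{multline}\label{aver}
\int_{\alpha+\tau}^{\beta-\tau}\Big((N-2)\|\nabla u(t)\|_{L^2}^2+\|v(t)\|_{L^2}^2\Big)dt\\
\le(\beta-\alpha-2\tau)\Big(4NH+C(\Gamma)(\tau^{-2}+\tau^{-4})\Big)+C(\Gamma,\tau).
\end{multline}
\end{proposition}

\begin{remark}
If $T^*=\infty$, we may divide \eqref{aver} by $\beta$, let $\beta\to\infty$ and then let $\tau\to\infty$. This gives $H\ge0$, which is Liu's theorem \cite{Liu}, here for data in the energy space.
\end{remark}

We begin with a local form of the virial identity of \cite{Merle96}. Throughout, $r=|x|$.

\begin{lemma}[Virial identity]\label{lem-viri}
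Let $a=a(r)$ be a smooth function on $\R^N$ such that the vector field $a(r)x$ is bounded together with its derivatives. For a radial solution $U$ to \eqref{Z}, define
\[
V_a(t):=\int a(r)\,x\cdot\big(\ima(\overline u\nabla u)+nv\big)dx.
\]
Then $V_a$ is of class $C^1$ and
\begin{equation}\label{viri}
\begin{aligned}
V_a'(t)&=\int(a+ra')\big(2|\nabla u|^2+|v|^2\big)dx+\int(Na+ra')\Big(n|u|^2+\frac12n^2-\frac12|v|^2\Big)dx\\
&\quad-\frac12\int\Delta(Na+ra')|u|^2dx.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For smooth solutions we have, summing over $k$,
\begin{align*}
\partial_t\ima(\overline u\partial_ju)&=-2\partial_k\rea(\partial_j\overline u\,\partial_ku)+\tfrac12\partial_j\Delta|u|^2-|u|^2\partial_jn,\\
\partial_t(nv_j)&=-\partial_k(v_jv_k)+\tfrac12\partial_j|v|^2-\tfrac12\partial_jn^2-n\partial_j|u|^2,
\end{align*}
where the second line uses $\partial_kv_j=\partial_jv_k$. We add these identities, multiply by $a(r)x_j$, sum over $j$ and integrate by parts. Since $\nabla u$ and $v$ are parallel to $x$, we obtain \eqref{viri}. Both $V_a$ and the right hand side of \eqref{viri} are continuous functionals on $X$, so the general case follows by approximating the data.
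\end{proof}

For $R>0$, we set
\[
a_R:=\frac{R^2}{R^2+r^2},\qquad w_R:=1-a_R=\frac{r^2}{R^2+r^2},\qquad V(R,t):=V_{a_R}(t),
\]
and
\[
D(R,t):=\int(N-2+w_R)|\nabla u|^2+w_Rn^2+|v|^2\,dx.
\]

\begin{lemma}\label{lem-GN}
Let $N\in\{2,3\}$, $R>0$ and let $f\in H^1(\R^N)$ be radial. Then
\begin{equation}\label{GN}
\int w_R|f|^4dx\le CR^{1-N}\|f\|_{L^2}^3\Big(\int(N-2+w_R)|\nabla f|^2dx\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
As $w_R$ is increasing, the argument of Strauss \cite{Strauss} gives
\[
w_R(r)|f(r)|^2\le2\int_r^\infty w_R(s)|f(s)||f'(s)|ds\le C\int\frac{w_R}{|x|^{N-1}}|f||\nabla f|dx.
\]
If $N=3$, then $w_R/|x|^2\le R^{-2}$. If $N=2$, then $w_R/|x|\le R^{-1}\sqrt{w_R}$. We apply the Cauchy-Schwarz inequality, multiply by $|f|^2$ and integrate.
\end{proof}

\begin{remark}
For $N=3$, this is in substance the endpoint case $b=2$, $p=3$ of the weighted Gagliardo-Nirenberg inequality in \cite[Lemma 2.4]{DMS}. For $N=2$, the weight has to stay on the gradient, as in \cite[Lemma 5.1]{DMS}.
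\end{remark}

\begin{lemma}\label{lem-viri-est}
Let $N\in\{2,3\}$ and let $U$ be a radial solution to \eqref{Z}. Then for all $R>0$,
\begin{gather}
\partial_tV\le NH-\frac14D+C\big(MR^{-2}+M^3R^{2-2N}\big),\label{V1}\\
|V|\le\frac R2(M+D),\qquad|\partial_RV|\le\frac12(M+D).\label{V2}
\end{gather}
\end{lemma}

\begin{proof}
We drop the subscript $R$. Since $-ra'=2aw$, we have
\[
\psi_1:=1-a-ra'=(1+2a)w,\qquad\psi_2:=N-Na-ra'=(N+2a)w.
\]
By the conservation of energy, \eqref{viri} can be written as
\begin{align*}
\partial_tV=NH&-\int(N-2+2\psi_1)|\nabla u|^2dx-\int\Big(N-1+\psi_1-\frac12\psi_2\Big)|v|^2dx\\
&-\int\psi_2\Big(n|u|^2+\frac12n^2\Big)dx+\frac12\int\Delta\psi_2|u|^2dx.
\end{align*}
We have $\psi_1\ge w$, $2w\le\psi_2\le5w$, $|\Delta\psi_2|\le CR^{-2}$ and $N-1+\psi_1-\frac12\psi_2\ge1$. Moreover, $n|u|^2+\frac12n^2\ge\frac14n^2-|u|^4$. Hence
\[
\partial_tV\le NH-\frac12D+5\int w|u|^4dx+CMR^{-2},
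\]
and \eqref{V1} follows from \eqref{GN} and Young's inequality.

Next, $ra=R\sqrt{aw}\le R\sqrt w$ and $r|\partial_Ra|=2(r/R)aw\le\sqrt w$. As
\[
\int\sqrt w\,\big(|u||\nabla u|+|n||v|\big)dx\le\frac12(M+D),
\]
we get \eqref{V2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-aver}]
We let the radius shrink to zero at both ends of the interval. Set
\[
\zeta(t):=\min\Big\{1,\frac{t-\alpha}\tau,\frac{\beta-t}\tau\Big\},\qquad R(t):=\frac{\tau\zeta(t)}{10},\qquad Y(t):=\zeta(t)^4V(R(t),t).
\]
The function $Y$ is continuous and piecewise $C^1$ on $(\alpha,\beta)$. By \eqref{V2}, it tends to zero at $\alpha$ and $\beta$.

On $(\alpha,\alpha+\tau)$ and $(\beta-\tau,\beta)$, \eqref{V2} gives
\[
4\zeta^3|\zeta'||V|+\zeta^4|R'||\partial_RV|\le\frac14\zeta^4(M+D).
\]
When we add $\zeta^4$ times \eqref{V1}, the terms containing $D$ cancel. Since $2N-2\le4$, we obtain
\[
Y'\le\zeta^4\Big(N|H|+\frac M4+CMR^{-2}+CM^3R^{2-2N}\Big)\le C(\Gamma,\tau).
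\]
On $(\alpha+\tau,\beta-\tau)$ we have $\zeta=1$ and $R=\tau/10$, so that
\[
Y'\le NH-\frac14\Big((N-2)\|\nabla u\|_{L^2}^2+\|v\|_{L^2}^2\Big)+C(\Gamma)(\tau^{-2}+\tau^{-4}).
\]
Integrating over $(\alpha,\beta)$ yields \eqref{aver}.
\end{proof}

\section{Growth of the energy norm}\label{S3}

No symmetry is assumed in this section. Given a solution $U$, we denote
\[
W(t):=1+\|n(t)\|_{L^2}^2+\|v(t)\|_{L^2}^2.
\]
The definition of $H$ gives
\[
\|\nabla u\|_{L^2}^2\le H+\|n\|_{L^2}\|u\|_{L^4}^2,\qquad\frac14\|n\|_{L^2}^2+\frac12\|v\|_{L^2}^2\le H+\|u\|_{L^4}^4.
\]
If $M+|H|\le\Gamma$, the inequality $\|u\|_{L^4}^4\lesssim\|\nabla u\|_{L^2}^N\|u\|_{L^2}^{4-N}$ then implies
\begin{equation}\label{equiv}
\|\nabla u\|_{L^2}\le C(\Gamma)W^{\frac1{4-N}},\qquad W\le C(\Gamma)\big(1+\|\nabla u\|_{L^2}^N\big).
\end{equation}
To control $\|U\|_X$, it is therefore enough to control $W$.

\begin{proposition}\label{prop-growth}
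Let $U\in C([s,t],X)$ be a solution to \eqref{Z} with $M+|H|\le\Gamma$. Then
\begin{equation}\label{growth}
\log\frac{W(t)}{W(s)}\le1+C(\Gamma)\int_s^tg(t')dt',\qquad
g:=\begin{cases}1+\|v\|_{L^2}^2&\text{if }N=2,\\ \|\nabla u\|_{L^2}^2&\text{if }N=3.\end{cases}
\end{equation}
\end{proposition}

The proof uses a linear estimate. It is essential for $N=3$ that the $L^2$ norm of $u$ does not appear in it.

\begin{lemma}\label{lem-lin}
Let $N\in\{2,3\}$ and let $J$ be a compact interval with $|J|\le1$. Let $u\in C(J,H^1)$ and $n,j\in C(J,L^2)$ satisfy
\[
i\partial_tu+\Delta u=nu,\qquad\partial_tn+\nabla\cdot j=0,\qquad\|n\|_{L^\infty(J,L^2)}\le1,\qquad\|j\|_{L^\infty(J,L^2)}\le1.
\]
Denote $A:=\sup_J(\|\nabla u\|_{L^2}+\|u\|_{L^6})$. Then
\begin{equation}\label{lin}
\|u\|_{L^2(J,L^\infty)}\lesssim A,\qquad\osc_J\int n|u|^2dx\lesssim|J|^{1/4}A^2,
\end{equation}
where $\osc_J$ stands for the oscillation on $J$.
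\end{lemma}

\begin{proof}
Let $K\ge L\ge1$ be dyadic numbers, and let $u_K=P_Ku$, $u_{\le L}$ and $u_{>L}$ be the usual Littlewood-Paley pieces. We have $\|nu\|_{L^{3/2}}\le A$. By Bernstein's inequality and the equation,
\begin{equation}\label{bern}
\|u_{\le L}\|_{L^\infty}+\|\nabla u_{\le L}\|_{L^3}\lesssim L^{1/2}A,\qquad\|\partial_tu_{\le L}\|_{L^3}\lesssim L^{3/2}A,\qquad\|u_{>L}\|_{L^3}\lesssim L^{-1/2}A.
\end{equation}

\textbf{Step 1.} We remove the term $F:=nu_{\le L}$ from the equation, by a simple version of the normal form in \cite{GN14}. We have $\|F\|_{L^2}\lesssim L^{1/2}A$ and
\[
\partial_tF=-\nabla\cdot F_1+F_2,\qquad F_1:=ju_{\le L},\qquad F_2:=j\cdot\nabla u_{\le L}+n\partial_tu_{\le L}.
\]
By \eqref{bern}, $\|F_1\|_{L^2}\lesssim L^{1/2}A$ and $\|F_2\|_{L^{6/5}}\lesssim L^{3/2}A$. The function $z:=u_K-\Delta^{-1}P_KF$ satisfies $\|z\|_{L^\infty(J,L^2)}\lesssim K^{-1}A$ and
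\[
i\partial_tz+\Delta z=P_K(nu_{>L})+i\Delta^{-1}P_K\nabla\cdot F_1-i\Delta^{-1}P_KF_2.
\]
Strichartz estimates \cite{KT} bound $z$ in $L^2(J,L^6)$ in terms of its data in $L^2$ and of the source in $L^1(J,L^2)+L^2(J,L^{6/5})$. For $N=3$ this is the endpoint estimate. For $N=2$ it follows from the admissible pair $(3,6)$ and $|J|\le1$. Since $K^{-2}L^{3/2}\le K^{-1}L^{1/2}$ and $\|\Delta^{-1}P_KF\|_{L^6}\lesssim K^{-1}L^{1/2}A$, we obtain
\begin{equation}\label{iter}
\|u_K\|_{L^2(J,L^6)}\lesssim K^{-1}L^{1/2}A+\|u_{>L}\|_{L^2(J,L^3)}.
\end{equation}

\textbf{Step 2.} We use \eqref{iter} twice. With $L=K$, \eqref{bern} gives $\|u_K\|_{L^2(J,L^6)}\lesssim K^{-1/2}A$. Interpolating with $\|u_K\|_{L^2}\lesssim K^{-1}A$ and summing over $K>L$, we get
\[
\|u_{>L}\|_{L^2(J,L^3)}\lesssim L^{-3/4}A.
\]
The choice $L\sim K^{4/5}$ in \eqref{iter} now gives $\|u_K\|_{L^2(J,L^6)}\lesssim K^{-3/5}A$. By Bernstein's inequality, $\|u_K\|_{L^2(J,L^\infty)}\lesssim K^{-1/10}A$. Together with $\|u_{\le1}\|_{L^\infty}\lesssim A$, this proves the first estimate in \eqref{lin}.

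\textbf{Step 3.} By \eqref{bern} and H\"older's inequality,
\[
\Big|\int n\big(|u|^2-|u_{\le L}|^2\big)dx\Big|\lesssim L^{-1/2}A^2
\]
and
\[
\Big|\frac d{dt}\int n|u_{\le L}|^2dx\Big|=\Big|\int j\cdot\nabla|u_{\le L}|^2+n\,\partial_t|u_{\le L}|^2\,dx\Big|\lesssim L^{3/2}A^2.
\]
Taking $L\sim|J|^{-1/2}$ gives the second estimate in \eqref{lin}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-growth}]
Implicit constants may depend on $\Gamma$. Let $\delta=\delta(\Gamma)\in(0,1)$ be small. Fix $t_0\in[s,t)$ and set
\[
W_0:=W(t_0),\qquad\lambda:=(2W_0)^{-\frac1{4-N}}\le1.
\]
Let $J=[t_0,t_1]\subset[s,t]$ be such that $|J|\le\delta\lambda^2$ and $W\le2W_0$ on $J$. By \eqref{equiv},
\[
B:=\sup_J\|\nabla u\|_{L^2}\lesssim\lambda^{-1}.
\]
The rescaled functions
\[
(\tilde u,\tilde n,\tilde j)(\sigma,y):=(\lambda u,\lambda^2n,\lambda^3v)(t_0+\lambda^2\sigma,\lambda y)
\]
satisfy the assumptions of Lemma \ref{lem-lin} on an interval of length at most $\delta$. Indeed, $\|\tilde n\|_{L^2}^2=\lambda^{4-N}\|n\|_{L^2}^2$ and $\|\tilde j\|_{L^2}^2=\lambda^{6-N}\|v\|_{L^2}^2$. By Sobolev embedding, the corresponding quantity $A$ obeys
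\[
A\lesssim\sup\|\tilde u\|_{H^1}\lesssim1\quad\text{if }N=2,\qquad A\lesssim\sup\|\nabla\tilde u\|_{L^2}=\lambda^{1/2}B\quad\text{if }N=3.
\]
The $L^2_tL^\infty_x$ norm of $u$ is invariant under this rescaling, so $\|u\|_{L^2(J,L^\infty)}\lesssim A$. In particular, $\nabla|u|^2\in L^1(J,L^2)$. The last two equations in \eqref{Z} then give $W'=-2\int v\cdot\nabla|u|^2dx$, whence
\begin{equation}\label{oscW}
\osc_JW\lesssim AB\|v\|_{L^2(J,L^2)}\lesssim
\begin{cases}\lambda W_0\|v\|_{L^2(J,L^2)}&\text{if }N=2,\\ |J|^{1/2}B^2&\text{if }N=3.\end{cases}
\end{equation}
In both cases, the right hand side is $O(\delta^{1/2}W_0)$. For $\delta$ small, we thus have $W\le\frac32W_0$ on $J$. By continuity, we may take $t_1=\min\{t,t_0+\delta\lambda^2\}$.

Suppose now that $|J|=\delta\lambda^2$. If $N=2$, then \eqref{oscW} gives
\[\frac{\osc_JW}{W_0}\lesssim\delta^{-1/2}|J|^{1/2}\|v\|_{L^2(J,L^2)}\le\delta^{-1/2}\int_Jg\,dt'.
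\]
If $N=3$, we write $\|\nabla u\|_{L^2}^2=H-\int n|u|^2dx-\frac12(W-1)$ and note that $\int n|u|^2dx=\lambda^{-1}\int\tilde n|\tilde u|^2dy$. From \eqref{lin} and \eqref{oscW}, we infer that $\osc_J\|\nabla u\|_{L^2}^2\lesssim\delta^{1/4}B^2$. Hence $\|\nabla u\|_{L^2}^2\ge B^2/2$ on $J$ for $\delta$ small, and
\[
\frac{\osc_JW}{W_0}\lesssim\lambda|J|^{1/2}B^2=\delta^{-1/2}|J|B^2\lesssim\delta^{-1/2}\int_Jg\,dt'.
\]
In either case, $\log(W(t_1)/W(t_0))\le C(\Gamma)\int_Jg\,dt'$.

We start from $t_0=s$ and iterate. Since $W$ is bounded on $[s,t]$, we reach $t$ in finitely many steps. The last interval may be shorter than $\delta\lambda^2$, but it contributes at most $\log2$. Summing over the intervals proves \eqref{growth}.
\end{proof}

\section{Bounds for global solutions}\label{S4}

We now combine the results of the last two sections.

\begin{proof}[Proof of Theorem \ref{theo-3d}]
We apply Proposition \ref{prop-aver} on $[t-\tau,t+\tau]$, with $\tau/2$ in place of $\tau$, and get
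\[
\int_{t-\tau/2}^t\|\nabla u(t')\|_{L^2}^2dt'\le C(\Gamma,\tau).
\]
Thus there is $s\in[t-\tau/2,t]$ with $\|\nabla u(s)\|_{L^2}\le C(\Gamma,\tau)$. By \eqref{equiv}, $W(s)\le C(\Gamma,\tau)$. Proposition \ref{prop-growth} gives $W(t)\le C(\Gamma,\tau)$, and \eqref{equiv} gives the bound on $\|U(t)\|_X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-GNW}]
It is proved in \cite{GNW} that, under \eqref{below}, the solution is unbounded in $X$ both on $[0,T^*)$ and on $(T_*,0]$. By Theorem \ref{theo-3d}, $T^*$ and $T_*$ are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-exp}]
Let $t\ge1$ and $\Gamma=1+M+|H|$. Proposition \ref{prop-aver} on $[0,t+1]$ with $\tau=1$ gives $\int_1^t\|v\|_{L^2}^2dt'\le C(\Gamma)t$. By \eqref{growth}, $W(t)\le W(1)e^{C(\Gamma)t}$. We conclude by \eqref{equiv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-life}]
Lower semicontinuity of $T^*$ is part of the local theory. Assume that upper semicontinuity fails at $U_0$. Then $T:=T^*(U_0)<\infty$, and there are $\tau\in(0,T)$ and $U_{0,k}\to U_0$ in $X_\rad$ such that $T^*(U_{0,k})>T+\tau$.

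The masses and energies of the solutions $U_k$ are bounded, and $U_k(\tau)\to U(\tau)$ in $X$. Propositions \ref{prop-aver} and \ref{prop-growth} show that $U_k$ is bounded in $C([\tau,T],X)$, uniformly in $k$. Since $U_k(t)\to U(t)$ for every $t\in[\tau,T)$, the solution $U$ is bounded on $[\tau,T)$. This contradicts the blow-up alternative.
\end{proof}

\section{Infinite time blow-up solutions}\label{S5}

In this section we prove Theorem \ref{theo-2d}. We take $N=2$ and fix $\omega>0$, on which all constants may depend.

\subsection{Solutions with minimal mass}
Denote $E(f):=\|\nabla f\|_{L^2}^2-\frac12\|f\|_{L^4}^4$, so that
\begin{equation}\label{H-split}
H=E(u)+\frac12\big\|n+|u|^2\big\|_{L^2}^2+\frac12\|v\|_{L^2}^2.
\end{equation}
We recall the following classical facts from Weinstein \cite{W83,W85} and Kwong \cite{Kwong}.
\begin{itemize}
\item $Q$ is smooth and decays exponentially, together with its derivatives.
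\item If $\|f\|_{L^2}\le\|Q\|_{L^2}$, then $E(f)\ge0$. For radial $f\ne0$, equality holds exactly when $f=e^{i\gamma}Q_\lambda$, where $Q_\lambda(x):=\lambda^{-1}Q(x/\lambda)$.
\item Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. On real radial functions, $\langle L_+f,f\rangle\gtrsim\|f\|_{H^1}^2$ if $f$ is orthogonal to $Q$ and to $Q+x\cdot\nabla Q$. Also $\langle L_-f,f\rangle\gtrsim\|f\|_{H^1}^2$ if $f$ is orthogonal to $Q$.
\end{itemize}
They have the following standard consequence.

\begin{lemma}[Coercivity]\label{lem-coer}
Let $f\in H^1(\R^2)$ be radial with $\|f\|_{L^2}=\|Q\|_{L^2}$, and set $\mu:=\|\nabla Q\|_{L^2}/\|\nabla f\|_{L^2}$. Then there is $\gamma\in\R$ such that $\eps:=\mu e^{-i\gamma}f(\mu\,\cdot)-Q$ satisfies
\[
\|\eps\|_{H^1}^2\lesssim\min\{1,\mu^2E(f)\}.
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $\mu=1$. Then $\|f\|_{H^1}=\|Q\|_{H^1}$, and only the case of small $E(f)$ needs a proof. The embedding of radial $H^1$ functions in $L^4$ is compact, so the second fact above shows that $f$ is close in $H^1$ to $\{e^{i\gamma}Q:\gamma\in\R\}$. By the implicit function theorem, there are $\gamma\in\R$ and $\sigma$ close to $1$ such that $\eta:=\sigma e^{-i\gamma}f(\sigma\,\cdot)-Q$ is small in $H^1$, $\rea\eta\perp Q+x\cdot\nabla Q$ and $\ima\eta\perp Q$. The mass constraint gives $\langle\rea\eta,Q\rangle=-\frac12\|\eta\|_{L^2}^2$ and
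\[
\sigma^2E(f)=\langle L_+\rea\eta,\rea\eta\rangle+\langle L_-\ima\eta,\ima\eta\rangle+O(\|\eta\|_{H^1}^3)\gtrsim\|\eta\|_{H^1}^2.
\]
Finally, $\sigma=\|\nabla(Q+\eta)\|_{L^2}/\|\nabla Q\|_{L^2}=1+O(\|\eta\|_{H^1})$, so that $\|\eps\|_{H^1}\lesssim\|\eta\|_{H^1}$.
\end{proof}

Let $U$ be a radial solution satisfying \eqref{MH}. By \eqref{H-split}, $\|v(t)\|_{L^2}\le\omega\kappa$. Proposition \ref{prop-growth} and the time reversal
\begin{equation}\label{reverse}
(u,n,v)(t)\mapsto(\overline u,n,-v)(-t)
\end{equation}
then show that $U$ is global, in agreement with \cite{GM2}. We define
\[
\mu(t):=\frac{\|\nabla Q\|_{L^2}}{\|\nabla u(t)\|_{L^2}},\qquad Z_\lambda(x):=-xQ_\lambda(x)^2.
\]
Note that $\|Z_\lambda\|_{L^2}=\kappa$ and $\||x|Z_\lambda\|_{L^2}=C\lambda$. We measure the distance from $U$ to an expanding ground state by
\[
G(t):=E(u)+\frac12\big\|n+|u|^2\big\|_{L^2}^2+\frac12\|v-\omega Z_\mu\|_{L^2}^2.
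\]
By \eqref{MH} and \eqref{H-split},
\begin{equation}\label{G}
G=2H-\omega\int v\cdot Z_\mu\,dx,\qquad0\le G\le4H.
\end{equation}
Let $\eps(t)$ be given by Lemma \ref{lem-coer} for $f=u(t)$. Since $\||u|^2-Q_\mu^2\|_{L^2}\lesssim\mu^{-1}\|\eps\|_{H^1}$, we have
\begin{equation}\label{close}
\mu^{-1}\|\eps\|_{H^1}+\|n+Q_\mu^2\|_{L^2}+\|v-\omega Z_\mu\|_{L^2}\lesssim G^{1/2}.
\end{equation}

We follow the scale $\mu$ through the equation for $n$, which does not involve the rapidly rotating phase of $u$. Set
\[
\Phi(y):=\int_{|y|}^\infty sQ(s)^2ds,\qquad h(\sigma):=\int Q(y)^2\Phi(\sigma y)dy,\qquad\Theta(\ell,t):=-\int n(t,x)\Phi(x/\ell)dx.
\]
We have $\nabla_x[\Phi(x/\ell)]=Z_\ell$ and $h'(\sigma)=-\sigma\int|y|^2Q(y)^2Q(\sigma y)^2dy$. Thus $h'<0$ on $(0,\infty)$ and $h'(1)=-\kappa^2$. From \eqref{close} and \eqref{Z}, we get for all $\ell>0$,
\begin{equation}\label{Theta}
|\Theta-h(\mu/\ell)|\lesssim\ell,\qquad\partial_t\Theta=-\int v\cdot Z_\ell\,dx,\qquad\ell\,\partial_\ell\Theta=\int nx\cdot Z_\ell\,dx.
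\end{equation}

\begin{lemma}\label{lem-rate}
Every radial solution satisfying \eqref{MH} obeys \eqref{max-rate}.
\end{lemma}

\begin{proof}
By \eqref{Theta}, $|\partial_t\Theta|\le\omega\kappa^2$. Taking $\ell=\mu(s)$, we find
\[
h\big(\mu(t)/\mu(s)\big)-h(1)\le\omega\kappa^2|t-s|+C\mu(s).
\]
Let $\omega'>\omega$. As $h'(1)=-\kappa^2$, there are $\delta>0$ and $\mu_0\in(0,\mu(0))$ such that
\[
h(e^{-\omega'\delta})-h(1)>\omega\kappa^2\delta+C\mu_0.
\]
If $\mu(s)\le\mu_0$, it follows that $\mu(t)>e^{-\omega'\delta}\mu(s)$ for $t\in[s,s+\delta]$. So the continuous function $\mu$ needs a time at least $\delta$ to pass from one of the levels $\mu_0e^{-m\omega'\delta}$, $m=0,1,\dots$, to the next. Hence $\mu(t)\ge\mu_0e^{-\omega'(t+\delta)}$ for $t\ge0$. We conclude by letting $\omega'\searrow\omega$.
\end{proof}

\subsection{A lower bound for the virial}
Let $\chi_0:\R\to[0,1]$ be smooth, with $\chi_0=1$ on $(-\infty,-2]$, $\chi_0=0$ on $[0,\infty)$ and $|\chi_0'|\le1$. For $\theta\in(0,1)$, we set
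\[
\chi(r):=\chi_0\big(\theta\log(r/\theta)\big),\qquad a:=\chi^2,\qquad\Omega:=\{x:|x|\ge\theta e^{-2/\theta}\}.
\]
Then $a=1$ outside $\Omega$, and
\begin{equation}\label{a}
0\le a\le1,\qquad ra\le\theta,\qquad|ra'|\le2\theta.
\end{equation}
In what follows, only the constants denoted by $C_\theta$ depend on $\theta$.

\begin{lemma}\label{lem-mono}
Let $U$ be a radial solution satisfying \eqref{MH}. At every time when $\mu\le1$, we have
\begin{gather}
\Big|V_a-\int v\cdot Z_\mu\,dx\Big|\le C\theta G+C_\theta\mu^2,\label{mono1}\\
V_a'\ge-C\theta G-C_\theta\mu^2.\label{mono2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{G}, \eqref{close} and the decay of $Q$,
\begin{equation}\label{ext1}
\|u\|_{L^2(\Omega)}\le C_\theta\mu,\qquad\|\nabla u\|_{L^2(\Omega)}+\|n\|_{L^2(\Omega)}+\|v\|_{L^2(\Omega)}\le CG^{1/2}+C_\theta\mu.
\end{equation}
The radial Sobolev inequality then gives
\begin{equation}\label{ext2}
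\int_\Omega|u|^4dx\le C_\theta\|u\|_{L^2(\Omega)}^3\|\nabla u\|_{L^2(\Omega)}\le C_\theta\mu^2.
\end{equation}

We first prove \eqref{mono1}. We change variables $x=\mu y$ and use that $Q$ is real and $|a(\mu y)y|\le\min\{|y|,\theta/\mu\}$. This yields
\[
\Big|\int ax\cdot\ima(\overline u\nabla u)dx\Big|\lesssim\|\eps\|_{H^1}+\theta\mu^{-1}\|\eps\|_{H^1}^2\lesssim\mu G^{1/2}+\theta G.
\]
Next, we write
\begin{align*}
\int ax\cdot v\,n\,dx-\int v\cdot Z_\mu\,dx&=\int(a-1)v\cdot Z_\mu\,dx+\omega\int ax\cdot Z_\mu\,(n+Q_\mu^2)dx\\
&\quad+\int ax\cdot(v-\omega Z_\mu)(n+Q_\mu^2)dx.
\end{align*}
By \eqref{close}, \eqref{a} and \eqref{ext1}, the three integrals on the right are bounded by $C_\theta\mu(G^{1/2}+\mu)$, $C\mu G^{1/2}$ and $C\theta G$, respectively. Young's inequality gives \eqref{mono1}.

We turn to \eqref{mono2}. For $N=2$, the identity \eqref{viri} reads
\begin{align*}
V_a'&=\int a\Big(2|\nabla u|^2-|u|^4+(n+|u|^2)^2\Big)dx\\
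&\quad+\int ra'\Big(2|\nabla u|^2+n|u|^2+\frac12n^2+\frac12|v|^2\Big)dx-\frac12\int\Delta(2a+ra')|u|^2dx.
\end{align*}
The integrands on the second line are supported in $\Omega$. By \eqref{a}, \eqref{ext1} and \eqref{ext2}, this line is bounded in absolute value by $C\theta G+C_\theta\mu^2$. The integral on the first line is at least
\[
\int\chi^2\big(2|\nabla u|^2-|u|^4\big)dx=2E(\chi u)+2\int\chi\Delta\chi|u|^2dx-\int(\chi^2-\chi^4)|u|^4dx.
\]
Since $\|\chi u\|_{L^2}\le\|Q\|_{L^2}$, we have $E(\chi u)\ge0$. The last two terms are bounded by $C_\theta\mu^2$, again by \eqref{ext1} and \eqref{ext2}. This proves \eqref{mono2}.
\end{proof}

\subsection{Proof of Theorem \ref{theo-2d}}
We first build solutions that expand from an arbitrarily small scale. Set $\ell(t):=e^{\omega t}$. For $k\in\mathbb N$, let $U_k=(u_k,n_k,v_k)$ be the solution to \eqref{Z} with
\[
U_k(-k)=\big(Q_{\ell(-k)},-Q_{\ell(-k)}^2,\omega Z_{\ell(-k)}\big).
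\]
It is radial and satisfies \eqref{MH}, so it is global.

\begin{proposition}\label{prop-unif}
There exist $T_0<0$ and $C>0$ such that for all $k>|T_0|$ and all $t\in[-k,T_0]$,
\begin{equation}\label{unif}
\inf_{\gamma\in\R}\|\ell e^{-i\gamma}u_k(t,\ell y)-Q\|_{H^1_y}+\|\ell^2n_k(t,\ell y)+Q^2\|_{L^2_y}+\|\ell v_k(t,\ell y)+\omega yQ^2\|_{L^2_y}\le C\ell,
\end{equation}
where $\ell=\ell(t)$.
\end{proposition}

\begin{proof}
We omit the index $k$. No constant below depends on $k$ or $T_0$. Let $T_0$ satisfy $2\ell(T_0)\le1$. At time $-k$, we have $\mu=\ell$, $G=0$ and $\Theta(\ell,-k)=h(1)$. Let $[-k,T]$ be the largest subinterval of $[-k,T_0]$ starting at $-k$ on which
\begin{equation}\label{boot}
\frac12\le\frac\mu\ell\le2.
\end{equation}

\textbf{Step 1. Estimate of $G$.} By \eqref{G}, \eqref{mono1} and \eqref{boot}, we have for $t\in[-k,T]$,
\[
G(t)\le-\omega\big(V_a(t)-V_a(-k)\big)+C\theta G(t)+C_\theta e^{2\omega t}.
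\]
We insert \eqref{mono2} and fix $\theta$ small enough to obtain
\[
G(t)\le\omega\int_{-k}^tG(s)ds+Ce^{2\omega t}.
\]
By Gronwall's inequality,
\begin{equation}\label{Gsmall}
G(t)\le Ce^{2\omega t}+C\int_{-k}^te^{\omega(t-s)}e^{2\omega s}ds\lesssim\ell(t)^2.
\end{equation}

\textbf{Step 2. Estimate of the scale.} By \eqref{Theta} and $\ell'=\omega\ell$,
\[
\frac d{dt}\Theta(\ell(t),t)=-\int(v-\omega xn)\cdot Z_\ell\,dx=-\int\Big((v-\omega Z_\mu)-\omega x(n+Q_\mu^2)\Big)\cdot Z_\ell\,dx.
\]
This is $O(\ell(t))$ by \eqref{close} and \eqref{Gsmall}. Integrating from $-k$ and using the first estimate in \eqref{Theta}, we get $|h(\mu/\ell)-h(1)|\lesssim\ell$. Since $h'<0$ on $[\frac12,2]$, it follows that
\begin{equation}\label{scale}
\Big|\frac{\mu(t)}{\ell(t)}-1\Big|\lesssim\ell(t).
\end{equation}
For $T_0$ sufficiently negative, this strictly improves \eqref{boot}, so $T=T_0$. Now \eqref{unif} follows from \eqref{close}, \eqref{Gsmall} and \eqref{scale}.
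\end{proof}

To pass to the limit, we use the uniqueness theorem of Masmoudi and Nakanishi \cite{MN}. It states that, for $N\le3$, a weak solution to \eqref{Z} that is bounded in $X$ on a time interval is determined there by its value at one time.

\begin{proof}[Proof of Theorem \ref{theo-2d}]
Let $I\subset(-\infty,T_0]$ be a compact interval. By \eqref{unif}, the sequence $U_k$ is bounded in $C(I,X)$. By \eqref{Z}, $\partial_tU_k$ is bounded in $C(I,H^{-1})$. The Arzel\`a-Ascoli theorem and a diagonal argument give a subsequence such that
\[
U_k(t)\rightharpoonup U(t)\ \text{ weakly in }X\quad\text{for every }t\le T_0.
\]
By radial compactness, $u_k(t)\to u(t)$ strongly in $L^4$. We may therefore pass to the limit in $n_ku_k$ and $|u_k|^2$. Thus $U$ is a radial weak solution to \eqref{Z}, locally bounded in $X$. By uniqueness, it coincides with the solution given by the local theory, so it is continuous in $X$ and conserves $M$ and $H$.

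By weak lower semicontinuity of the norms and compactness of the set of phases, $U$ satisfies \eqref{unif} for all $t\le T_0$. Letting $t\to-\infty$, we find $M=\|Q\|_{L^2}^2$ and, by \eqref{H-split},
\[
H\ge\lim_{t\to-\infty}\frac12\|v(t)\|_{L^2}^2=\frac12\omega^2\kappa^2.
\]
The opposite inequality follows from weak lower semicontinuity, because $\int n_k|u_k|^2dx\to\int n|u|^2dx$. Hence $U$ satisfies \eqref{MH} and extends to a global solution. Its image under \eqref{reverse} satisfies \eqref{asym} for all $t\ge|T_0|$. Finally, \eqref{max-rate} is Lemma \ref{lem-rate}.
\end{proof}

\end{document}
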